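\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\ftop}{f_{\mathrm{top}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{The entropies of subshifts of finite type over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real numbers are the sofic entropy, for all sofic approximations at once, of a subshift of finite type over a non-abelian free group of finite rank. They are the logarithms of the real algebraic numbers $\lambda \geq 1$, and each is attained by a strongly irreducible subshift. This is the counterpart for free groups of the theorems of Lind for $\Z$ and of Hochman and Meyerovitch for $\Z^d$. The result extends to all finitely generated virtually free groups which are not virtually cyclic. We also show that the maximal f-invariants of subshifts of finite type over free groups are, when finite, exactly the logarithms of the positive real algebraic numbers.
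\end{abstract}
\maketitle

\section{Introduction}

A subshift of finite type is specified by a finite amount of data, so over a given countable group only countably many numbers can be the entropy of one. It is a basic problem of symbolic dynamics to say which numbers these are. Over $\Z$ the answer is arithmetic: Lind \cite{L84} proved that they are the non-negative rational multiples of logarithms of Perron numbers. Over $\Z^d$ with $d \geq 2$ the answer belongs to recursion theory: Hochman and Meyerovitch \cite{HM10} proved that they are the non-negative reals which are computable from above. Barbieri \cite{Ba21} carried the second answer over to several further classes of amenable groups. The work of Bowen \cite{B10a, B10b} and Kerr--Li \cite{KL11} has given entropy a meaning for actions of all sofic groups, and so the problem can be posed for non-amenable groups as well. As far as we know it has not been solved for any of them. There is a new difficulty, namely that sofic entropy depends on an auxiliary choice. Airey, Bowen and Lin \cite{ABL22} found a subshift of finite type over a virtually free group whose entropy fills an interval as this choice varies. So we ask for the numbers which occur regardless of the choice, and we find them for free and virtually free groups.

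We recall the definition informally and leave the details to Section \ref{SEC DEFN}. A sofic approximation $\Sigma$ to a group $\Gamma$ is a sequence of finite sets $V_i$ on which $\Gamma$ almost acts, almost freely. If $X \subseteq A^\Gamma$ is a subshift of finite type, abbreviated SFT, then the local rule defining $X$ can be tested on labelings $V_i \rightarrow A$. Let $\cN_i(\delta)$ be the number of labelings which break the rule at no more than $\delta |V_i|$ points. The \emph{sofic entropy} of $X$ is
$$h_\Sigma(X) = \inf_{\delta > 0} \ \limsup_{i \rightarrow \infty} \frac{1}{|V_i|} \log \cN_i(\delta).$$
All logarithms are natural. Here is our main result.

\begin{thm} \label{THM MAIN}
Let $\Gamma$ be a finitely generated virtually free group which is not virtually cyclic, and let $h \geq 0$ be a real number. The following are equivalent.
\begin{enumerate}
\item[\rm (i)] The number $e^h$ is algebraic.
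\item[\rm (ii)] There is a strongly irreducible SFT $X$ over $\Gamma$ such that $h_\Sigma(X) = h$ for every sofic approximation $\Sigma$.
\item[\rm (iii)] For every sofic approximation $\Sigma$ there is an SFT $X$ over $\Gamma$ such that $h_\Sigma(X) = h$.
\end{enumerate}
\end{thm}

Thus free groups lie strictly between $\Z$ and $\Z^2$. Over $\Z$ the number $e^h$ is an algebraic integer, and none of its conjugates has larger modulus. Over a free group both restrictions disappear, so that for instance $\log(3/2)$ and $\log(3 - \sqrt{2})$ are entropies. On the other hand $h = 1$ is an entropy over $\Z^2$ but fails the conditions of the theorem. For one fixed $\Sigma$ the set of entropies can be larger, by the example of \cite{ABL22}, and we do not determine that set.

The construction behind the implication from (i) to (ii) needs nothing from the group except a free subgroup.

\begin{thm} \label{THM REAL}
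Let $\Gamma$ be a countable sofic group containing a non-abelian free group, and let $\lambda \geq 1$ be a real algebraic number. Then there is a strongly irreducible SFT $X$ over $\Gamma$ with $h_\Sigma(X) = \log \lambda$ for every sofic approximation $\Sigma$.
\end{thm}

Free groups carry a second entropy, Bowen's f-invariant \cite{B10a}, which requires no choices but may be negative. For a subshift $X$ over a finitely generated free group, let $\ftop(X)$ be the supremum of the f-invariants of the invariant probability measures on $X$, or $-\infty$ if there are none. We solve the realization problem for this invariant too.

\begin{thm} \label{THM FTOP}
Let $G$ be a non-abelian free group of finite rank. A real number is equal to $\ftop(X)$ for some SFT $X$ over $G$ if and only if it is the logarithm of a positive real algebraic number.
\end{thm}

The proof is effective, which has the following consequence.

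\begin{cor} \label{COR COMP}
Let $X$ be an SFT over a finitely generated free group. The algebraic number $e^{\ftop(X)}$ can be computed exactly from a local rule for $X$. If $h_\Sigma(X)$ does not depend on $\Sigma$, then it equals $\ftop(X)$.
\end{cor}

The proof that entropies are logarithms of algebraic numbers has two steps. Bowen's theory of Markov processes \cite{B10d} turns $\ftop(X)$ into the solution of a finite-dimensional maximization problem, and we show that its exponential is algebraic. We then use Bowen's count of labelings of random actions \cite{B10c} to place $\ftop(X)$ between two sofic entropies. The second step follows known lines: Hayes \cite{H16} obtained such bounds for the f-invariant of a measure, and a similar passage from random to deterministic approximations is made in \cite{ABL22}. To reach virtually free groups we use that entropy scales with the index of a subgroup, as Seward \cite{S14} did for the f-invariant.

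Most of the novelty is in the construction. We cut the cosets of a cyclic subgroup into long blocks, and we would like a block of length $\ell$ to have exactly $\lambda^\ell / 2$ states. This is usually not an integer. We therefore let the number of states depend on a few neighboring blocks, in such a way that it is nearly constant and its conditional mean given any one neighbor is exactly right. On a tree the rounding errors then cancel. They also cancel asymptotically on every sofic approximation, by a cluster expansion in the manner of \cite{KP86} whose terms vanish on trees as in the loop series of \cite{CC06}. That weak interactions lead to entropies which are independent of the approximation was shown for Gibbs measures by Alpeev \cite{A17}.

\subsection*{Organization}
Section \ref{SEC DEFN} fixes notation. Section \ref{SEC MARKOV} shows that $e^{\ftop(X)}$ is algebraic, and Section \ref{SEC RANDOM} compares $\ftop$ with sofic entropy. The rounding procedure is developed in Section \ref{SEC ROUND} and is used in Section \ref{SEC REAL} to prove Theorems \ref{THM REAL} and \ref{THM FTOP}. Section \ref{SEC VIRT} treats virtually free groups and completes the proof of Theorem \ref{THM MAIN}.

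\section{Definitions and notation} \label{SEC DEFN}

Let $\Gamma$ be a countable group and $A$ a finite set. The group acts on $A^\Gamma$ by $(g \cdot x)(g') = x(g^{-1} g')$. A \emph{local rule} consists of a finite set $D \subseteq \Gamma$ and a set $\mathcal{A} \subseteq A^D$. It defines the SFT
$$X = \{x \in A^\Gamma : (x(gd))_{d \in D} \in \mathcal{A} \text{ for all } g \in \Gamma\}.$$
We call $X$ \emph{strongly irreducible} if there is a finite $K \subseteq \Gamma$ with the following property: whenever $E, E' \subseteq \Gamma$ satisfy $EK \cap E' = \varnothing$ and $x, y \in X$, some $z \in X$ agrees with $x$ on $E$ and with $y$ on $E'$.

A \emph{sofic approximation} to $\Gamma$ is a sequence $\Sigma$ of maps $\sigma_i : \Gamma \rightarrow \Sym(V_i)$, with $V_i$ finite and non-empty, satisfying two conditions. For all $g, g' \in \Gamma$ the proportion of $v \in V_i$ with $\sigma_i(gg')v = \sigma_i(g)\sigma_i(g')v$ tends to $1$, and for all $g \neq 1$ the proportion of points fixed by $\sigma_i(g)$ tends to $0$.

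Given $\sigma : \Gamma \rightarrow \Sym(V)$ we write $vg$ for $\sigma(g^{-1})v$. If $\sigma$ is a homomorphism then this is a right action. An \emph{error} of a labeling $x \in A^V$ is a point $v$ with $(x(vd))_{d \in D} \notin \mathcal{A}$, and $\err(x)$ is the number of errors. We set
$$\cN(\sigma, \delta) = |\{x \in A^V : \err(x) \leq \delta |V|\}|, \qquad h_\Sigma(X) = \inf_{\delta > 0} \limsup_{i \rightarrow \infty} \frac{\log \cN(\sigma_i, \delta)}{|V_i|}.$$
This is the topological sofic entropy of Kerr and Li \cite{KL11}; see \cite[Section 2]{ABL22}. (The definition given there ranges over all neighborhoods of $X$. It reduces to ours because, by compactness, each neighborhood contains all configurations obeying the rule on a large enough finite set.) In particular $h_\Sigma(X)$ is a topological conjugacy invariant. It lies in $\{-\infty\} \cup [0, \log |A|]$, and it is unchanged if $\err$ is altered by a bounded factor or by $o(|V_i|)$.

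It is often easier to penalize errors than to limit their number. For $\beta > 0$ define
$$Z_\beta(X, \sigma) = \sum_{x \in A^V} e^{-\beta \, \err(x)}, \qquad P_\beta(X, \sigma) = \frac{1}{|V|} \log Z_\beta(X, \sigma).$$
The quantity $P_\beta$ is non-increasing in $\beta$ and is at most $\log |A|$.

\begin{lem} \label{LEM SOFT}
We have $h_\Sigma(X) = \lim_{\beta \rightarrow \infty} \limsup_{i \rightarrow \infty} P_\beta(X, \sigma_i)$.
\end{lem}

\begin{proof}
For all $\beta, \delta > 0$,
$$e^{-\beta \delta |V|} \cN(\sigma, \delta) \leq Z_\beta(X, \sigma) \leq \cN(\sigma, \delta) + |A|^{|V|} e^{-\beta \delta |V|}.$$
Take growth rates along $\Sigma$. In the first inequality let $\delta \rightarrow 0$. In the second let $\beta \rightarrow \infty$ and then $\delta \rightarrow 0$.
\end{proof}

From now on $G$ denotes a free group with a finite basis $S$ of size $r \geq 1$. A sofic approximation to $G$ can be replaced by the sequence of actions which agrees with it on $S$, since this changes $\err$ by $o(|V_i|)$. So we only consider sofic approximations to $G$ which consist of actions. The \emph{Schreier graph} of an action on $V$ has an edge from $v$ to $vs$ for each $v \in V$ and $s \in S$. A point $v$ is \emph{$R$-free} if $vg \neq v$ for all $g \neq 1$ of word length at most $R$. The action is \emph{$R$-good} if at most $|V|/R$ points fail to be $R$-free. A sequence of actions is a sofic approximation precisely when, for each $R$, all but finitely many terms are $R$-good.

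A \emph{nearest neighbor} SFT over $G$ is one of the form
$$X = \{x \in A^G : (x(g), x(gs)) \in E_s \text{ for all } g \in G, \ s \in S\},$$
where $E_s \subseteq A \times A$. For these we let $\err(x)$ count the pairs $(v, s)$ with $(x(v), x(vs)) \notin E_s$. Every SFT over $G$ is conjugate to a nearest neighbor one, by the usual effective recoding: the new symbols are the patterns on a ball containing $D$ which obey the rule at the identity, and adjacent patterns are required to agree on their overlap.

\section{Markov processes and algebraic numbers} \label{SEC MARKOV}

Throughout this section $X \subseteq A^G$ is a nearest neighbor SFT, and $\sH$ denotes Shannon entropy.

\begin{defn}
A \emph{weight} is a tuple $W = (\pi, (W_s)_{s \in S})$ in which $\pi$ is a probability vector on $A$ and each $W_s$ is a probability vector on $A \times A$ with both marginals equal to $\pi$. We put
$$\Phi(W) = (1 - 2r) \sH(\pi) + \sum_{s \in S} \sH(W_s), \qquad \err(W) = \sum_{s \in S} W_s\big((A \times A) \setminus E_s\big).$$
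\end{defn}

The weights form a compact rational polytope, and so do the weights with $\err(W) = 0$. An invariant probability measure $\mu$ on $A^G$ has a weight $W^\mu$, given by the laws of $x(1)$ and of $(x(1), x(s))$. It is supported on $X$ if and only if $\err(W^\mu) = 0$. We need only the following facts about the f-invariant $f_G(\mu)$.

\begin{thm}[Bowen \cite{B10a, B10d}] \label{THM BOWEN}
The f-invariant is a measure conjugacy invariant. Every invariant probability measure $\mu$ on $A^G$ satisfies $f_G(\mu) \leq \Phi(W^\mu)$, with equality if $\mu$ is a Markov process. Every weight is the weight of an invariant Markov process.
\end{thm}

It follows that $\ftop$ is a topological conjugacy invariant and that
\begin{equation} \label{EQ FTOP}
\ftop(X) = \max \{\Phi(W) : \err(W) = 0\},
\end{equation}
where the maximum of the empty set is $-\infty$. The function $\Phi$ is transcendental, and it may have a continuum of maximizers. Nevertheless its critical values are of a special kind.

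\begin{prop} \label{PROP ALG}
The number $e^{\ftop(X)}$ is algebraic, and it can be computed exactly from the sets $E_s$.
\end{prop}

\begin{proof}
If no weight has $\err(W) = 0$, which is decidable, then the number is $0$. So assume otherwise. List the coordinates of a weight as $(w_j)$, so that $\Phi(W) = -\sum_j c_j w_j \log w_j$ with each $c_j$ equal to $1$ or $1 - 2r$.

Fix a set $I$ of coordinates. Let $\mathcal{O}$ be the set of weights with $\err(W) = 0$ whose non-zero coordinates are exactly those in $I$, and suppose that it is non-empty. Then $\mathcal{O}$ is an open subset of a rational affine space, so it contains a rational point $W^0$, and $\Phi$ is smooth on it. Every tangent vector $y$ to $\mathcal{O}$ satisfies $\sum_j c_j y_j = 0$, because $\pi$ and each $W_s$ have total mass one. Hence the derivative of $\Phi$ at $W$ in the direction $y$ is
$$-\sum_{j \in I} c_j y_j \log w_j.$$
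So the set $\mathcal{C}$ of critical points of $\Phi$ on $\mathcal{O}$ is cut out by the equations $\prod_{j \in I} w_j^{c_j y_j} = 1$, where $y$ runs over a basis of integer tangent vectors. In particular $\mathcal{C}$ is semialgebraic and defined over $\Q$.

For $W \in \mathcal{C}$ we may take $y = W - W^0$, and we find that $\Phi(W) = -\sum_{j \in I} c_j w_j^0 \log w_j$. If $q$ is a common denominator for $W^0$, then on $\mathcal{C}$ we have
$$e^{q \Phi(W)} = \prod_{j \in I} w_j^{-q c_j w_j^0}.$$
The right side is a rational function of $W$ with rational coefficients. By the Tarski--Seidenberg theorem, $e^{q\Phi}(\mathcal{C})$ is a semialgebraic subset of the line defined over $\Q$, and a description of it can be computed. Moreover $\mathcal{C}$, being semialgebraic, is a finite union of connected smooth submanifolds \cite{BCR}, and $\Phi$ is constant on each since its derivative vanishes there. So $e^{q\Phi}(\mathcal{C})$ is finite, and therefore consists of algebraic numbers.

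A maximizer in \eqref{EQ FTOP} is a critical point of $\Phi$ on the set $\mathcal{O}$ which contains it. Thus $e^{\ftop(X)}$ is the largest of the finitely many algebraic numbers in the sets $e^{\Phi}(\mathcal{C})$, as $I$ varies.
\end{proof}

\section{Sofic entropy and the f-invariant} \label{SEC RANDOM}

We keep the assumption that $X$ is a nearest neighbor SFT over $G$. In this section $\sigma$ is a random action of $G$ on $\{1, \ldots, n\}$, in which the elements of $S$ act as independent uniform permutations. A labeling $x$ has an \emph{empirical weight}, given by the frequencies of the symbols $x(v)$ and of the pairs $(x(v), x(vs))$. The next two lemmas are known (see \cite{B10c} and \cite{ABL22}), and we give their short proofs in the form we need. Let
$$\Phi_\beta(X) = \max_W \big(\Phi(W) - \beta \, \err(W)\big),$$
the maximum being over all weights. By compactness and \eqref{EQ FTOP}, $\Phi_\beta(X)$ decreases to $\ftop(X)$ as $\beta \rightarrow \infty$.

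\begin{lem} \label{LEM FIRST}
If $W$ is a weight and $nW$ is integral, then the expected number of labelings with empirical weight $W$ is $\exp(n \Phi(W) + O(\log n))$, uniformly in $W$. Consequently
$$\limsup_{n \rightarrow \infty} \frac{1}{n} \log \EE Z_\beta(X, \sigma) = \Phi_\beta(X).$$
\end{lem}

\begin{proof}
Choosing first the labeling and then the permutations, we see that the expected number is
$$\frac{n!}{\prod_i (n\pi(i))!} \cdot \prod_{s \in S} \frac{\prod_i \big((n \pi(i))!\big)^2}{n! \, \prod_{i, j} (n W_s(i, j))!}.$$
Stirling's formula gives the first claim. The second follows since there are polynomially many empirical weights and rational weights are dense.
\end{proof}

\begin{lem} \label{LEM GOOD}
For every $R$ and $C$, the probability that $\sigma$ is not $R$-good is less than $e^{-Cn}$ for all large $n$.
\end{lem}

\begin{proof}
Choose a maximal family of vertex-disjoint simple cycles of length at most $R$ in the Schreier graph. Every point which is not $R$-free is within distance $2R$ of one of them. So there is $c > 0$, depending only on $R$ and $r$, such that an action which is not $R$-good has $m = \lceil cn \rceil$ disjoint cycles of this kind. We take $c$ so small that $mR \leq n/2$ for large $n$. Any $j \leq n/2$ prescribed labeled edges are all present with probability at most $(2/n)^j$. There are at most $(2rn)^j$ possible labeled cycles of length $j$. Hence the expected number of families of $m$ disjoint cycles is at most $\big(\sum_{j \leq R} (4r)^j\big)^m / m!$, which decays faster than any exponential in $n$.
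\end{proof}

\begin{prop} \label{PROP BETWEEN}
There are sofic approximations $\Sigma^-$ and $\Sigma^+$ to $G$ such that
$$h_{\Sigma^-}(X) \leq \ftop(X) \leq h_{\Sigma^+}(X),$$
and these inequalities remain true when $\Sigma^-$ and $\Sigma^+$ are replaced by subsequences.
\end{prop}

\begin{proof}
Fix $i \in \N$. By Lemmas \ref{LEM FIRST} and \ref{LEM GOOD} and Markov's inequality, for large $n$ there is an $i$-good action $\sigma_i^-$ with $P_\beta(X, \sigma_i^-) \leq \Phi_\beta(X) + 1/i$ for $\beta = 1, \ldots, i$. By Lemma \ref{LEM SOFT} the sequence $\Sigma^- = (\sigma_i^-)$ is as required.

For $\Sigma^+$ we may assume that $\ftop(X) > -\infty$. Choose a rational weight $W$ with $\err(W) = 0$ and $\Phi(W) > \ftop(X) - 1/i$. Let $n$ be a large multiple of its denominators. The expected number of labelings with no errors is then at least $e^{n(\ftop(X) - 1/i)}$. No action has more than $|A|^n$ labelings, so by Lemma \ref{LEM GOOD} the actions which are not $i$-good contribute less than half of this. Hence some $i$-good action $\sigma_i^+$ has at least $e^{n(\ftop(X) - 2/i)}$ labelings with no errors. Put $\Sigma^+ = (\sigma_i^+)$.
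\end{proof}

Corollary \ref{COR COMP} follows at once from Propositions \ref{PROP ALG} and \ref{PROP BETWEEN}. To handle clause (iii) of Theorem \ref{THM MAIN}, where the subshift may depend on the approximation, we blend countably many approximations in random proportions. Disjoint unions were used in \cite{ABL22} to see that the finite entropies of one system form an interval.

\begin{prop} \label{PROP AVOID}
Let $h$ be a real number such that $e^h$ is transcendental. Then there is a sofic approximation $\Sigma$ to $G$ such that no SFT $X$ over $G$ has $h_\Sigma(X) = h$.
\end{prop}

\begin{proof}
It suffices to consider the countably many nearest neighbor SFTs with alphabets of the form $\{1, \ldots, q\}$. Call a sofic approximation $(\sigma_i)$ \emph{convergent} if $P_\beta(X, \sigma_i)$ converges for all these $X$ and all $\beta \in \N$. Since $-\beta r \leq P_\beta(X, \sigma) \leq \log |A|$, every sofic approximation has a convergent subsequence. We have $\ftop(X) \neq h$ by Proposition \ref{PROP ALG}. So Proposition \ref{PROP BETWEEN} provides convergent sofic approximations $\Sigma_1, \Sigma_2, \ldots$ such that for each $X$ there is a $j$ with $h_{\Sigma_j}(X) \neq h$. Write $p_j(X, \beta)$ for the limit of $P_\beta(X, \cdot)$ along $\Sigma_j$.

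Let $w_1, w_2, \ldots$ be positive numbers with sum $1$. For each $i$ and each $j \leq i$, choose an $i$-good term of $\Sigma_j$ whose values $P_\beta(X, \cdot)$ are within $1/i$ of $p_j(X, \beta)$ for the first $i$ pairs $(X, \beta)$ in a fixed enumeration. Let $\sigma_i$ be a disjoint union of copies of these actions in which the $j$th occupies a proportion of the points within $i^{-2}$ of $w_j / (w_1 + \cdots + w_i)$. Then $\Sigma = (\sigma_i)$ is a sofic approximation. As $Z_\beta$ is multiplicative over disjoint unions, $P_\beta(X, \sigma_i)$ tends to $\sum_j w_j p_j(X, \beta)$. Lemma \ref{LEM SOFT} and monotone convergence give
$$h_\Sigma(X) = \sum_j w_j h_{\Sigma_j}(X).$$

Now let $w_j$ be proportional to $\xi_j$, where the $\xi_j$ are independent and uniform in $(0, 2^{-j})$. If some $h_{\Sigma_j}(X)$ is $-\infty$ then so is $h_\Sigma(X)$. Otherwise $h_\Sigma(X) = h$ says that $\sum_j \xi_j (h_{\Sigma_j}(X) - h) = 0$. The coefficients here are bounded and not all zero, so this has probability zero. Hence almost every choice works for all $X$.
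\end{proof}

The last lemma of this section will let us lower $\ftop$ by taking products.

\begin{lem} \label{LEM PROD}
Let $X$ and $Y$ be nearest neighbor SFTs over $G$. If $h_\Sigma(X)$ equals the same real number $h$ for all $\Sigma$, then $\ftop(X \times Y) = h + \ftop(Y)$.
\end{lem}

\begin{proof}
Fix $\epsilon > 0$. There is an $i$ such that $P_i(X, \sigma) \leq h + \epsilon$ for all $i$-good actions $\sigma$. Indeed, otherwise a sequence of counterexamples would be a sofic approximation with entropy at least $h + \epsilon$, by Lemma \ref{LEM SOFT}. For the same reason, for each $\beta$ there is an $R$ such that $P_\beta(X, \sigma) \geq h - \epsilon$ for all $R$-good $\sigma$. So for $\beta \geq i$, Lemmas \ref{LEM FIRST} and \ref{LEM GOOD} show that
$$\limsup_{n \rightarrow \infty} \frac{1}{n} \log \EE \big[ Z_\beta(X, \sigma) Z_\beta(Y, \sigma) \big]$$
is within $\epsilon$ of $h + \Phi_\beta(Y)$. An edge is an error for a pair of labelings exactly when it is an error for at least one of them, so
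$$Z_\beta(X, \sigma) Z_\beta(Y, \sigma) \leq Z_\beta(X \times Y, \sigma) \leq Z_{\beta/2}(X, \sigma) Z_{\beta/2}(Y, \sigma).$$
Apply Lemma \ref{LEM FIRST} to $X \times Y$, let $\beta \rightarrow \infty$, and then let $\epsilon \rightarrow 0$.
\end{proof}

\section{Unbiased rounding} \label{SEC ROUND}

We turn to the construction. The proposition below replaces certain large algebraic numbers by random integers. The essential requirement is (i), that knowing any one of the random inputs creates no bias. For the rest of the paper $n$ denotes a block length.

\begin{prop} \label{PROP ROUND}
Let $\lambda > 1$ be a real algebraic number. There is $k \in \N$ such that for all large $n$ there exist a positive integer $Q$, numbers $p_0, p_1 \in [1/3, 2/3]$ with sum $1$, and functions
$$N_{\ell, t} : \Omega^k \rightarrow \{1, 2, 3, \ldots\} \qquad (\ell \in \{n, n+1\}, \ t \in \{0, 1\}),$$
where $\Omega = \{0, 1\} \times \Z/Q\Z$, with the following properties. Give $\Omega$ the probability measure $\nu(t, u) = p_t / Q$, let $\omega_1, \ldots, \omega_k$ be independent with law $\nu$, and put $\tau_{\ell, t} = p_t \lambda^\ell / (2Q)$. Then
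\begin{enumerate}
\item[\rm (i)] $\EE[N_{\ell, t}(\omega_1, \ldots, \omega_k) \mid \omega_j] = \tau_{\ell, t}$ for each $j$;
\item[\rm (ii)] $|N_{\ell, t} / \tau_{\ell, t} - 1| \leq 12 \lambda^{-n/2}$ everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
We first pass from algebraic numbers to rational ones, and then from rational numbers to integers. Implied constants depend only on $\lambda$.

Let $d$ be the degree of $\lambda$. Let $\Lambda \subseteq \Q(\lambda)$ be the additive group spanned by $1, \lambda, \ldots, \lambda^{d-1}$, and let $\|\cdot\|$ be the maximum norm in this basis. The $\Q$-linear map $U \mapsto (U(\lambda), U'(\lambda))$, from rational polynomials of degree less than $2d$ to $\Q(\lambda)^2$, is injective. Indeed a polynomial in its kernel is divisible by the square of the minimal polynomial of $\lambda$. By dimension the map is bijective. So for each $\tau \in \Q(\lambda)$ there is a unique such polynomial $U_\tau$ with
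$$U_\tau(\lambda) = \tau, \qquad U_\tau'(\lambda) = 0.$$
Let $\Psi_\tau(z_1, \ldots, z_{2d})$ be its polar form: the symmetric rational polynomial, of degree at most one in each variable, with $\Psi_\tau(z, \ldots, z) = U_\tau(z)$. It depends $\Q$-linearly on $\tau$. By symmetry each first partial derivative of $\Psi_\tau$ at $(\lambda, \ldots, \lambda)$ equals $U_\tau'(\lambda) / (2d) = 0$. Therefore
\begin{equation} \label{EQ POLAR}
\Psi_\tau(z_1, \ldots, z_{2d}) = \tau + \sum_{J \subseteq \{1, \ldots, 2d\}, \ |J| \geq 2} c_J \prod_{j \in J} (z_j - \lambda), \qquad c_J = O(\|\tau\|).
\end{equation}

Fix a positive multiple $M$ of $6$ such that $M^j \lambda^j \in \Lambda$ and $\|\lambda^j\| \leq M^j$ for all $j \geq 0$, and such that $M \Psi_\tau$ has integer coefficients for all $\tau \in \Lambda$. The first two conditions can be met because multiplication by $\lambda$ is given by a rational matrix. Fix $\kappa \in \N$ with $M \leq \lambda^{\kappa/2}$, and put
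$$m = 2\kappa(4d + 2) + 1, \qquad k = 2d + 2m.$$
For $n \geq \max(4, \kappa)$ let $Q = M^{\lfloor n / \kappa \rfloor}$ and $L = M^{2n}$. Note that $Q \leq \lambda^{n/2}$. Let $c$ be the integer with $c + 1 \leq L\lambda < c + 2$, and define
$$p_1 = \frac{L\lambda - c}{3}, \qquad p_0 = 1 - p_1, \qquad z(t) = \frac{c + 3t}{L} \quad (t = 0, 1).$$
Then $p_0, p_1 \in [1/3, 2/3]$. The rational numbers $z(0)$ and $z(1)$ are within $2/L$ of $\lambda$, and $p_0 z(0) + p_1 z(1) = \lambda$.

Let $\tau$ be one of the four numbers $\tau_{\ell, t}$. Write $\omega_j = (t_j, u_j)$ and set
$$Y = \Psi_\tau(z(t_1), \ldots, z(t_{2d})).$$
The variables $z(t_j) - \lambda$ are independent with mean zero, and every product in \eqref{EQ POLAR} has at least two factors. Hence $\EE[Y \mid \omega_j] = \tau$ for every $j \leq k$. Now $6Q\tau$ is either $(L\lambda - c)\lambda^\ell$ or $(c + 3 - L\lambda)\lambda^\ell$, so $\|\tau\| = O(L M^n)$. By \eqref{EQ POLAR},
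$$|Y - \tau| = O(\|\tau\| L^{-2}) = O(M^{-n}),$$
which is at most $1$ for large $n$. Also $Q M^{n+3} \tau \in \Lambda$, so $Q M^{n+4} L^{2d} \, Y$ is an integer. This multiplier divides $Q M^{(4d+2)n}$, which divides $Q^m$ because $\lfloor n/\kappa \rfloor \geq n / (2\kappa)$. Thus $Y \in Q^{-m} \Z$.

Finally, for $1 \leq i \leq m$ let $y_i \in \{0, \ldots, Q - 1\}$ represent $u_{2d + 2i - 1} + u_{2d + 2i}$, and define
$$\rho = \sum_{i=1}^m y_i Q^{-i}, \qquad N_{\ell, t} = \lfloor Y + \rho \rfloor.$$
Conditionally on any one $\omega_j$, the variable $\rho$ is uniform on $Q^{-m}\Z \cap [0, 1)$ and independent of $Y$. For such a $\rho$ and any $y \in Q^{-m}\Z$ the mean of $\lfloor y + \rho \rfloor$ is $y$. This proves (i). Since $|N_{\ell, t} - \tau| \leq 2$ and $\tau \geq \lambda^{n/2}/6$, we obtain (ii), and $N_{\ell, t}$ is positive for large $n$.
\end{proof}

The next lemma will show that the rounding errors do not accumulate. Consider a finite family of independent random variables. Let $(\phi_c)_{c \in C}$ be finitely many functions, each depending on a specified subset of the variables. Make $C$ into a graph by joining two indices when their subsets meet. Call $c \in C$ \emph{$R$-null} if $\EE \prod_{c' \in \gamma} \phi_{c'} = 0$ for every connected set $\gamma \ni c$ with $|\gamma| < R$.

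\begin{lem} \label{LEM CLUSTER}
Suppose that the graph $C$ has degrees at most $\Delta$, where $\Delta \geq 1$, and that $|\phi_c| \leq \eta$ for all $c$, where $4e(\Delta + 1)\eta \leq 1$. Then for $R \geq 2$,
$$\Big| \log \EE \prod_{c \in C} (1 + \phi_c) \Big| \leq 2^{2 - R} |C| + |\{c \in C : c \text{ is not $R$-null}\}|.$$
\end{lem}

\begin{proof}
For $D \subseteq C$ let $\Xi(D) = \EE \prod_{c \in D} (1 + \phi_c) > 0$. For $c \in D$ the ratio $\Xi(D) / \Xi(D \setminus \{c\})$ is a weighted average of $1 + \phi_c$, so it lies in $[1 - \eta, 1 + \eta]$. In particular its logarithm has absolute value at most $1$.

Expand the product, and group the terms involving $\phi_c$ according to the connected component $\gamma$ which contains $c$. By independence,
$$\Xi(D) - \Xi(D \setminus \{c\}) = \sum_{\substack{c \in \gamma \subseteq D \\ \gamma \text{ connected}}} \Big( \EE \prod_{c' \in \gamma} \phi_{c'} \Big) \cdot \Xi(D \setminus \bar\gamma),$$
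where $\bar\gamma$ consists of $\gamma$ and its neighbors. Removing indices one at a time, we get
$$\Xi(D \setminus \bar\gamma) \leq (1 - \eta)^{-(\Delta + 1)|\gamma|} \, \Xi(D \setminus \{c\}) \leq 2^{|\gamma|} \, \Xi(D \setminus \{c\}).$$
At most $(e\Delta)^j$ connected sets of size $j$ contain $c$. So if $c$ is $R$-null, the ratio $\Xi(D) / \Xi(D \setminus \{c\})$ differs from $1$ by at most $\sum_{j \geq R} (2e\Delta\eta)^j \leq 2^{1 - R}$, and its logarithm has absolute value at most $2^{2-R}$. The lemma follows on writing $\Xi(C)$ as a product of $|C|$ such ratios.
\end{proof}

\section{Realization of entropies} \label{SEC REAL}

Let $\Gamma$ be a countable sofic group, and let $a, b \in \Gamma$ freely generate a subgroup $F$. Fix a real algebraic number $\lambda > 1$. Take $k$ from Proposition \ref{PROP ROUND}, and fix $n \geq k$ so large that the proposition applies and
$$\Delta = (k + 1)(n + 1), \qquad \eta = 12 \lambda^{-n/2}$$
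satisfy $4e(\Delta + 1)\eta \leq 1$. We keep the notation of the proposition, and we let $N^*$ be the largest value of the functions $N_{\ell, t}$.

\begin{defn}
The alphabet $A$ consists of the tuples $(\ell, i, \omega, j)$ having a \emph{length} $\ell \in \{n, n+1\}$, a \emph{position} $i \in \{0, \ldots, \ell - 1\}$, a \emph{color} $\omega \in \Omega$, and an \emph{index} $j \in \{1, \ldots, N^*\}$. Let $X_\lambda$ be the SFT of those $x \in A^\Gamma$ which obey the following two rules at each $g \in \Gamma$. Here $x(g) = (\ell, i, \omega, j)$ and $\omega = (t, u)$.
\begin{enumerate}
\item[(R1)] If $i < \ell - 1$ then $x(ga) = (\ell, i + 1, \omega, j)$. If $i = \ell - 1$ then $x(ga)$ has position $0$.
\item[(R2)] If $i = 0$ then $j \leq N_{\ell, t}(\omega_1, \ldots, \omega_k)$, where $\omega_1, \ldots, \omega_k$ are the colors at the points $gb, gab, \ldots, ga^{k-1}b$.
\end{enumerate}
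\end{defn}

A \emph{block} in $\Gamma$, or in any set with a right action of $F$, is a sequence of distinct points $v, va, \ldots, va^{\ell - 1}$ with $\ell \in \{n, n+1\}$. Its \emph{targets} are the points $vb, vab, \ldots, va^{k-1}b$. Rule (R1) says that each coset $g \langle a \rangle$ is tiled by blocks, each with one color and one index. Rule (R2) bounds the index of a block in terms of its color and the colors of its targets. The index $1$ is always allowed.

\begin{lem} \label{LEM IRRED}
The subshift $X_\lambda$ is strongly irreducible.
\end{lem}

\begin{proof}
The rules do not link different cosets $gF$, so we may assume $\Gamma = F$. Let $x, y \in X_\lambda$, and let $E, E'$ be at distance greater than $n^2 + 4n + 3$ in the word metric. Keep, with their colors, the blocks of $x$ which come within distance $n + 1$ of $E$ and the blocks of $y$ which come within distance $n + 1$ of $E'$. These two families lie within distance $2n + 1$ of $E$ and $E'$ respectively.

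On each coset $g \langle a \rangle$, consider the maximal intervals which are not yet covered. A finite interval between two blocks of $x$, or between two blocks of $y$, is already tiled in that configuration. A finite interval between a block of $x$ and a block of $y$ has at least $n^2$ points, so it can be tiled by blocks of lengths $n$ and $n + 1$. An infinite interval can be tiled by blocks of length $n$. Color the new blocks arbitrarily. Let the blocks which meet $E \cup E'$ keep their indices, and give index $1$ to all others. The targets of a block meeting $E \cup E'$ have kept their colors, so (R2) holds everywhere. The result agrees with $x$ on $E$ and with $y$ on $E'$.
\end{proof}

Now fix a sofic approximation $\Sigma$ to $\Gamma$. The rules involve only elements of $F$. So, as in Section \ref{SEC DEFN}, we may compute $h_\Sigma(X_\lambda)$ from the actions of $F$ on the sets $V_i$ determined by the permutations $v \mapsto va$ and $v \mapsto vb$. These form a sofic approximation to $F$. We drop the subscript from $V_i$, and $o(|V|)$ refers to the limit along $\Sigma$.

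A \emph{packing} is a family $\cP$ of disjoint blocks in $V$. A block $B \in \cP$ is \emph{active} if its targets lie in $k$ distinct blocks $B_1, \ldots, B_k$ of $\cP$, all different from $B$. A \emph{decoration} of $\cP$ assigns a color to every block, and to every active block an index permitted by (R2). Let $Z(\cP)$ be the number of decorations. The following estimate is the heart of the argument.

\begin{lem} \label{LEM PACK}
There is a constant $C$, depending only on the subshift, with the following property. If a packing $\cP$ leaves $u$ points uncovered, then it has at most $u + o(|V|)$ inactive blocks, and
$$\big| \log Z(\cP) - |V| \log \lambda + |\cP| \log 2 \big| \leq Cu + o(|V|).$$
The terms $o(|V|)$ are uniform in $\cP$.
\end{lem}

\begin{proof}
Each point is a target of at most one block. If all targets of an inactive block are covered, then two of the blocks $B, B_1, \ldots, B_k$ coincide, and so the first point of $B$ is not $(3n + 2)$-free. This gives the bound on the number of inactive blocks.

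Given colors $\omega_B = (t_B, u_B)$, an active block $B$ of length $\ell(B)$ has
$$N_{\ell(B), t_B}(\omega_{B_1}, \ldots, \omega_{B_k}) = \frac{\lambda^{\ell(B)}}{2} \cdot \nu(\omega_B) \cdot (1 + \phi_B)$$
permitted indices, where
$$\phi_B = \frac{N_{\ell(B), t_B}(\omega_{B_1}, \ldots, \omega_{B_k})}{\tau_{\ell(B), t_B}} - 1.$$
To obtain $Z(\cP)$ we multiply over active blocks and sum over colors. Inserting a factor $\nu(\omega_B) \in [1/(3Q), 1]$ for each inactive block changes the logarithm by $O(u) + o(|V|)$. It turns the sum into
$$\prod_{B \text{ active}} \frac{\lambda^{\ell(B)}}{2} \ \cdot \ \EE \prod_{B \text{ active}} (1 + \phi_B),$$
where the colors are now independent with law $\nu$. The logarithm of the first product is $|V| \log \lambda - |\cP| \log 2$, up to $O(u) + o(|V|)$. It remains to show that the logarithm of the expectation is $o(|V|)$.

By Proposition \ref{PROP ROUND} we have $|\phi_B| \leq \eta$, and $\phi_B$ has conditional mean zero given any one of its $k + 1$ variables. A block contains at most $n + 1$ targets, so each variable of $\phi_B$ occurs in at most $n + 1$ other functions. Thus Lemma \ref{LEM CLUSTER} applies with our $\Delta$ and $\eta$. We claim that for each $R$ all but $o(|V|)$ active blocks are $R$-null. Since $R$ is arbitrary, this will finish the proof.

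Let $\gamma$ be a connected set of fewer than $R$ active blocks which contains $B$. The blocks whose colors occur in the functions indexed by $\gamma$ lie in a ball around the first point of $B$ whose radius depends only on $n$ and $R$. For all but $o(|V|)$ points this ball induces a tree in the Schreier graph, and we assume that it does so here. Contract each of these blocks to a vertex, which gives a tree again, and choose a root. For $B' \in \gamma$, the variables of $\phi_{B'}$ are the vertices of a star, formed by the $b$-edges from $B'$ to its targets. Different stars have no edge in common, since each $b$-edge starts in only one block.

Call the vertex of a star nearest to the root its top, and choose $B' \in \gamma$ whose star has its top as far from the root as possible. Suppose that another star contains a vertex $y$ of this star other than the top. The edge from $y$ toward the root belongs to the star of $B'$, so $y$ must be the top of the other star. This contradicts the choice of $B'$. Hence $\phi_{B'}$ shares at most one variable with the other functions indexed by $\gamma$. Conditioning on the variables of those functions shows that $\EE \prod_{B'' \in \gamma} \phi_{B''} = 0$, as claimed.
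\end{proof}

The factor $2^{-|\cP|}$ in this lemma is designed to cancel the freedom in the choice of lengths, as we now verify.

\begin{prop} \label{PROP ENTROPY}
We have $h_\Sigma(X_\lambda) = \log \lambda$.
\end{prop}

\begin{proof}
The permutation $a$ has $o(|V|)$ cycles on $V$, because for each $R$ only $o(|V|)$ points lie on cycles of length at most $R$. Mark a point on each cycle.

We begin with the lower bound. On each cycle, start at the marked point and lay down consecutive blocks, choosing each length by a fair coin, for as long as at least $n + 1$ points of the cycle are uncovered. Let $\mathfrak{F}$ be the set of packings which can result. A packing $\cP \in \mathfrak{F}$ occurs with probability $2^{-|\cP|}$, and it leaves $o(|V|)$ points uncovered. By Lemma \ref{LEM PACK},
$$\sum_{\cP \in \mathfrak{F}} Z(\cP) \geq \lambda^{|V|} e^{-o(|V|)} \sum_{\cP \in \mathfrak{F}} 2^{-|\cP|} = \lambda^{|V|} e^{-o(|V|)}.$$
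A decorated packing gives a labeling of $V$ if we assign index $1$ to the inactive blocks and put a fixed symbol of non-zero position at the uncovered points. Different decorated packings give different labelings. Errors occur only at uncovered points and their $a$-predecessors, so there are $o(|V|)$ of them. Therefore $h_\Sigma(X_\lambda) \geq \log \lambda$.

For the upper bound, let $x$ be a labeling with at most $\delta |V|$ errors. Consider the sequences $v, va, \ldots, va^{\ell - 1}$ which contain no error and for which $x(v)$ has length $\ell$ and position $0$. By (R1) the point $va^i$ of such a sequence has position $i$, so these sequences form a packing $\cP$. By (R1) again, a point $w$ is covered provided that none of the points $wa^i$ with $|i| \leq n + 1$ is an error. So at most $\delta' |V|$ points are uncovered, where $\delta' = (2n + 3)\delta$. The labeling $x$ is determined by $\cP$, a decoration of $\cP$, the indices of the inactive blocks, and the symbols at the uncovered points. Hence Lemma \ref{LEM PACK} bounds the number of such labelings by
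$$\lambda^{|V|} \, e^{O(\delta)|V| + o(|V|)} \sum_{\cP} 2^{-|\cP|},$$
where the sum is over packings with at most $\delta' |V|$ uncovered points.

We estimate this sum with the uncovered set fixed. For a given interval, the sum of $2^{-(\text{number of blocks})}$ over its tilings is at most $1$, since it is the probability that lengths chosen by a fair coin fill the interval exactly. A cycle with an uncovered point breaks into intervals, so it contributes a factor of at most $1$. A fully covered cycle contributes at most $n + 1$, as we see by cutting it at the start of the block containing the marked point. The product of these factors is at most $e^{o(|V|)}$. For $\delta' < 1/2$ the number of possible uncovered sets is at most $e^{\sH(\delta', 1 - \delta')|V|}$. Letting $\delta \rightarrow 0$ gives $h_\Sigma(X_\lambda) \leq \log \lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM REAL}]
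For $\lambda = 1$ take the subshift with one point. For $\lambda > 1$ take $X_\lambda$, whose definition does not involve $\Sigma$, and apply Lemma \ref{LEM IRRED} and Proposition \ref{PROP ENTROPY}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM FTOP}]
Necessity is Proposition \ref{PROP ALG}. Conversely, let $\lambda > 0$ be algebraic. Since $r \geq 2$, we can choose $q \in \N$ with $\lambda q^{r-1} > 1$. By Theorem \ref{THM REAL} there is an SFT $X$ over $G$, which we recode to be nearest neighbor, with $h_\Sigma(X) = \log(\lambda q^{r-1})$ for all $\Sigma$. Let $Y \subseteq (\Z/q\Z)^G$ be defined by $y(gs) = y(g) + 1$ for all $g \in G$ and $s \in S$. The only weight with no errors has $\pi$ uniform and $\sH(W_s) = \log q$, so $\ftop(Y) = (1 - r) \log q$ by \eqref{EQ FTOP}. Lemma \ref{LEM PROD} gives $\ftop(X \times Y) = \log \lambda$.
\end{proof}

\section{Virtually free groups} \label{SEC VIRT}

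To carry Proposition \ref{PROP AVOID} over to virtually free groups we need to know how entropy changes on passing to a subgroup of finite index. Seward \cite{S14} proved that the f-invariant is multiplied by the index. For sofic entropy the same holds, for elementary reasons, provided that one uses the induced approximation.

\begin{lem} \label{LEM INDEX}
Let $G$ be a finitely generated free subgroup of finite index in a group $\Gamma$, and let $\Sigma$ be a sofic approximation to $G$. There is a sofic approximation $\Sigma'$ to $\Gamma$ such that for every SFT $X$ over $\Gamma$, the restricted action $G \acts X$ is conjugate to an SFT over $G$ and
$$h_\Sigma(G \acts X) = |\Gamma : G| \cdot h_{\Sigma'}(\Gamma \acts X).$$
\end{lem}

\begin{proof}
Let $T$ be a transversal of the right cosets of $G$. For $t \in T$ and $\gamma \in \Gamma$ write $t\gamma = c(t, \gamma) \, t^\gamma$ with $c(t, \gamma) \in G$ and $t^\gamma \in T$. A right action of $G$ on $V$ induces the right action
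$$(v, t)\gamma = (v \, c(t, \gamma), \, t^\gamma)$$
of $\Gamma$ on $V \times T$. If $\gamma \neq 1$ fixes $(v, t)$, then $t \gamma t^{-1}$ is a non-trivial element of $G$ which fixes $v$. So the actions induced from $\Sigma$ form a sofic approximation $\Sigma'$.

Identify $x \in A^\Gamma$ with the configuration $g \mapsto (x(gt))_{t \in T}$ in $(A^T)^G$. This identification is $G$-equivariant. The rule for $X$ at the points $gt$, for $t \in T$, becomes a local rule at $g$ which defines the image of $X$. In the same way labelings of $V \times T$ by $A$ correspond to labelings of $V$ by $A^T$. A point $v$ is an error for the new rule exactly when some $(v, t)$ is an error for the old one, so the numbers of errors agree up to a factor of $|T|$. The formula follows since $|V \times T| = |\Gamma : G| \cdot |V|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM MAIN}]
Let $G \leq \Gamma$ be a free subgroup of finite index. It is finitely generated, and it is non-abelian because $\Gamma$ is not virtually cyclic. The group $\Gamma$ is residually finite and hence sofic. So (i) implies (ii) by Theorem \ref{THM REAL}, and clearly (ii) implies (iii).

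Suppose that (i) fails. Then $e^{|\Gamma : G| h}$ is transcendental as well. By Proposition \ref{PROP AVOID} there is a sofic approximation $\Sigma$ to $G$ for which no SFT over $G$ has entropy $|\Gamma : G| \cdot h$. By Lemma \ref{LEM INDEX}, no SFT over $\Gamma$ has entropy $h$ with respect to $\Sigma'$. Thus (iii) fails.
\end{proof}

By Theorem \ref{THM REAL}, clause (i) of Theorem \ref{THM MAIN} implies clause (ii) for every countable sofic group with a non-abelian free subgroup. Our proof of the converse depends on the Markov processes of Theorem \ref{THM BOWEN}, which live on trees. This suggests the following question.

\begin{prob}
Let $\Gamma$ be a finitely presented sofic group which contains a non-abelian free group but is not virtually free, for example the fundamental group of a closed surface of genus two. Is there an SFT over $\Gamma$ whose sofic entropy is the same real number $h$ for all sofic approximations, with $e^h$ transcendental?
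\end{prob}

\begin{thebibliography}{99}

\bibitem{ABL22} D. Airey, L. Bowen and Y. F. Lin, \emph{A topological dynamical system with two different positive sofic entropies}, Trans. Amer. Math. Soc. Ser. B 9 (2022), 35--98.

\bibitem{A17} A. Alpeev, \emph{Random ordering formula for sofic and Rokhlin entropy of Gibbs measures}, arXiv:1705.08559.

\bibitem{Ba21} S. Barbieri, \emph{On the entropies of subshifts of finite type on countable amenable groups}, Groups Geom. Dyn. 15 (2021), 607--638; corrigendum in arXiv:1905.10015.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, Berlin, 1998.

\bibitem{B10a} L. Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010), 1387--1400.

\bibitem{B10b} L. Bowen, \emph{Measure conjugacy invariants for actions of countable sofic groups}, J. Amer. Math. Soc. 23 (2010), 217--245.

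\bibitem{B10c} L. Bowen, \emph{The ergodic theory of free group actions: entropy and the f-invariant}, Groups Geom. Dyn. 4 (2010), 419--432.

\bibitem{B10d} L. Bowen, \emph{Non-abelian free group actions: Markov processes, the Abramov--Rohlin formula and Yuzvinskii's formula}, Ergodic Theory Dynam. Systems 30 (2010), 1629--1663.

\bibitem{CC06} M. Chertkov and V. Chernyak, \emph{Loop series for discrete statistical models on graphs}, J. Stat. Mech. (2006), P06009.

\bibitem{H16} B. Hayes, \emph{Fuglede--Kadison determinants and sofic entropy}, Geom. Funct. Anal. 26 (2016), 520--606.

\bibitem{HM10} M. Hochman and T. Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. 171 (2010), 2011--2038.

\bibitem{KL11} D. Kerr and H. Li, \emph{Entropy and the variational principle for actions of sofic groups}, Invent. Math. 186 (2011), 501--558.

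\bibitem{KP86} R. Koteck\'y and D. Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986), 491--498.

\bibitem{L84} D. Lind, \emph{The entropies of topological Markov shifts and a related class of algebraic integers}, Ergodic Theory Dynam. Systems 4 (1984), 283--300.

\bibitem{S14} B. Seward, \emph{A subgroup formula for f-invariant entropy}, Ergodic Theory Dynam. Systems 34 (2014), 263--298.

\end{thebibliography}

\end{document}
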